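# Self-gravitating wave maps in 1+2 dimensions at regularity $s>7/6$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study wave maps into the hyperbolic plane coupled to $(1+2)$-dimensional gravity, that is, the Einstein vacuum equations with one spacelike Killing field. For large data on the torus and every $s>7/6$, we prove that $H^s$ data have a development, that the $H^s$ norm controls the lifespan, and that higher regularity persists. The scaling exponent is $1$, and general quasilinear theory requires $s>7/4$.

The main step is an interaction Morawetz estimate for null forms. Its proof uses neither a parametrix nor a Lipschitz bound on the metric.

## 1. Introduction

Let $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, and let $\mathbb H^2$ be the upper half plane with the metric $|du|^2/(2(\operatorname{Im}u)^2)$ and inner product $\langle\cdot,\cdot\rangle$. A *self-gravitating wave map* consists of a Lorentzian metric $g$ on $I\times\mathbb T^2$ and a map $u:I\times\mathbb T^2\to\mathbb H^2$ which are critical for
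$$\mathcal L(g,u)=\int\big(R_g-|du|_g^2\big)\,d\mathrm{vol}_g .$$
Thus $u$ is a wave map on the spacetime that it generates:
$$\operatorname{tr}_g\mathbf D\,du=0,\qquad \operatorname{Ric}(g)=\langle du,du\rangle. \tag{1.1}$$
This is the reduction of the $(1+3)$-dimensional Einstein vacuum equations by a spacelike $U(1)$ symmetry [18]. There $\operatorname{Im}u$ is the squared length of the Killing field and $\operatorname{Re}u$ is its twist potential.

*Elliptic formulation.* We use the mean curvature $t\ne0$ of the slices as time, and conformal coordinates on each slice:
$$g=-N^2dt^2+e^{2\gamma}\sigma_{jk}(t)(dx^j+\beta^jdt)(dx^k+\beta^kdt),\qquad\det\sigma=1,\quad \textstyle\int\beta\,dx=0 .$$
Let $H$ be the trace-free part of the second fundamental form, and let $v=e^{2\gamma}N^{-1}(\partial_t-\beta\cdot\nabla)u$. Raised indices and $\Delta$ refer to $\sigma$. Then (1.1) consists of the constraints
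$$\partial^jH_{jk}=-\langle v,\partial_ku\rangle,\qquad-2\Delta\gamma+\tfrac12t^2e^{2\gamma}=e^{-2\gamma}(|H|^2+|v|^2)+|\nabla u|^2,\tag{1.2}$$
the equations for the lapse and shift
$$\begin{gathered}-\Delta N+\mathcal VN=e^{2\gamma},\qquad\mathcal V=e^{-2\gamma}(|H|^2+|v|^2)+\tfrac12t^2e^{2\gamma},\\ \partial_j\beta_k+\partial_k\beta_j-\sigma_{jk}\operatorname{div}\beta=\dot\sigma_{jk}+2Ne^{-2\gamma}H_{jk},\end{gathered}\tag{1.3}$$
and the evolution equations
$$\begin{gathered}\mathbf D_tv=\mathbf D_j(\beta^jv+N\partial^ju),\qquad(\partial_t-\beta\cdot\nabla)\gamma=\tfrac12(\operatorname{div}\beta-tN),\\ \partial_tH^j_k=\partial_l(\beta^lH^j_k)-H^l_k\partial_l\beta^j+H^j_l\partial_k\beta^l\\ {}-\big[\partial^j\partial_kN-\partial^jN\partial_k\gamma-\partial^j\gamma\,\partial_kN+N\langle\partial^ju,\partial_ku\rangle\big]^{\rm tf}.\end{gathered}\tag{1.4}$$
Here tf denotes the trace-free part. A *solution* has $N>0$ and satisfies (1.2)–(1.4) in distributions.

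*Initial data.* An $H^s$ data set at $t_0\neq0$ is a solution $(\sigma_0,\gamma_0,H_0,u_0,v_0)$ of (1.2) with $(u_0,v_0)\in H^s\times H^{s-1}$ and $(\gamma_0,H_0)\in W^{2,6/5}\times W^{1,6/5}$. Write $\bar H$ for the mean of $H^j_k$. The *size* of the data is
$$|t_0|+|t_0|^{-1}+|\sigma_0|+|\bar H_0|+\|\gamma_0\|_{L^\infty}+\|1/\operatorname{Im}u_0\|_{L^\infty}+\|(u_0,v_0)\|_{H^s\times H^{s-1}}.$$
Any nontrivial choice of $\sigma_0,\bar H_0,u_0,v_0$ with zero total momentum determines a data set (Lemma A.2).

The scale-invariant exponent for (1.1) is $s=1$. Our main result comes within $1/6$ of it.

**Theorem 1.1.** *Let $s>7/6$ and $M\ge1$. There is $T=T(s,M)>0$ such that every $H^s$ data set of size at most $M$ has a solution on $I=[t_0-T,t_0+T]$ with*
$$(u,v)\in C(I;H^s\times H^{s-1}),\quad \gamma,N,\beta\in C(I;W^{1,3}),\quad H\in C(I;L^3),\quad\sigma\in C^1(I).$$
*This solution is a limit, in these spaces, of smooth solutions on $I$. For all $s'\ge s$,*
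$$\sup_I\|(u,v)\|_{H^{s'}\times H^{s'-1}}\le C(s,s',M)\big(1+\|(u_0,v_0)\|_{H^{s'}\times H^{s'-1}}\big).\tag{1.5}$$
*For smooth data it is the classical smooth solution.*

In particular, a smooth solution cannot break down while its size stays bounded for one $s>7/6$. No smallness, polarization or further symmetry is assumed. We do not prove uniqueness for rough data, and the range $1<s\le 7/6$ remains open.

*Differentiated formulation.* Most of the paper concerns a priori bounds for smooth solutions. For these, put
$$\psi=\frac{e^{i\chi}\,du}{\sqrt2\operatorname{Im}u},\qquad A=\frac{d\operatorname{Re}u}{\operatorname{Im}u}-d\chi,\qquad A_\perp=A_0-\beta^jA_j .$$
Choose the real function $\chi$ so that $\partial_1A_1+\partial_2A_2=0$ and $A_\perp$ has mean zero. In this frame $\mathbf D=\partial+iA$, and
$$d\psi+iA\wedge\psi=0,\qquad dA=2\operatorname{Re}\psi\wedge\operatorname{Im}\psi.\tag{1.6}$$
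A tilde denotes spatial components in a $\sigma$-orthonormal frame, so $\tilde\nabla=\sigma^{-1/2}\nabla$ and $\tilde\beta=\sigma^{1/2}\beta$. Set
$$c=Ne^{-\gamma},\qquad Z=e^{-\gamma}\tilde\nabla N,\qquad p=c^{-1}(\psi_0-\beta^j\psi_j),\qquad q=\tilde\psi .$$
Then $e^\gamma p$ represents $v$. The first line of (1.4) and the first identity in (1.6) give
$$\begin{aligned}(\partial_t-\beta\cdot\nabla)p&=c\tilde\nabla\cdot q+\tfrac12(\operatorname{div}\beta)p+Z\cdot q-iA_\perp p+ic\tilde A\cdot q+\tfrac12tNp,\\ (\partial_t-\beta\cdot\nabla)q&=c\tilde\nabla p+p\tilde\nabla c+q_k\tilde\nabla\tilde\beta_k-iA_\perp q+ic\tilde Ap+(\partial_t\sigma^{-1/2})\sigma^{1/2}q .\end{aligned}\tag{1.7}$$
With $U=(p,q)\in\mathbb C^3$ we abbreviate this as
$$\partial_tU=\mathcal A\cdot\nabla U+BU,\qquad\mathcal A\cdot\xi=\beta\cdot\xi+c\mathcal M(\xi),\qquad\mathcal M(\xi)(p,q)=(\tilde\xi\cdot q,\;p\tilde\xi).$$
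The classical *null forms* are the components of
$$Q(U,U')=(pq'-p'q,\;q\wedge q',\;pp'-q\cdot q').$$

Fix $r\in(\frac16,\frac14)$ and write $r=\frac16+4\varepsilon$. An *envelope of order $k\ge1$* is a sequence $a_\lambda$, indexed by dyadic $\lambda\geq1$, with $a_1\ge1$ and $2^{-k}\le a_{2\lambda}/a_\lambda\le2^{-r}$. With $f_\lambda=P_\lambda f$ the Littlewood–Paley pieces and $\bar A$ the mean of $(A_1,A_2)$, let
$$\|f\|_{(j)}=\sup_\lambda\lambda^ja_\lambda^{-1}\|f_\lambda\|_{L^2},\qquad\mathcal N(t)=|\sigma|+|\bar H|+|\bar A|+\|\gamma\|_{L^\infty}+\|U\|_{(0)}.$$

**Theorem 1.2.** *There is $T=T(r,k,M)>0$ with the following property. Let $a$ be an envelope of order $k$. Consider a smooth solution on an interval $I\ni t_0$ with $|I|\le T$, and suppose that $a_1$, $|t_0|^{\pm1}$ and $\mathcal N(t_0)$ are at most $M$. Then $\mathcal N\le M+1$ on $I$, and*
$$\big\||x-y|^{\frac{\varepsilon-1}2}Q\big(U_\lambda(t,x),U_{\lambda'}(t,y)\big)\big\|_{L^2_{t,x,y}}\lesssim\min(\lambda,\lambda')^\varepsilon a_\lambda a_{\lambda'} .$$

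### 1.1. Previous works

On Minkowski space, null form estimates go back to Klainerman and Machedon [11]. Two-dimensional wave maps were treated for $s>1$ by Klainerman and Selberg [15], and at the critical exponent by Tataru [23] and Tao [22]. Gavrus, Jao and Tataru [7] proved well-posedness for $s>1$ on a *prescribed* metric with $\partial^2g\in L^2L^\infty$. Their paper is our starting point. In (1.1), however, $\partial^2g$ behaves like $(\partial u)^2$, so their hypothesis is not available.

Global regularity for (1.1) is a long-standing problem; see Andersson, Gudapati and Szeftel [1] for the equivariant case. Choquet-Bruhat and Moncrief [5] proved local existence at the $H^2$ level on compact surfaces. On $\mathbb R^2$, the elliptic gauge was developed by Huneau and Luk [8], and by Touati [25], who obtained a continuation criterion at the $H^2$ level. Without symmetry, $H^2$ is the regularity of the bounded $L^2$ curvature theorem [13].

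To our knowledge, the lowest published exponent for general $U(1)$ data is $s>7/4$, which follows from Smith and Tataru [21]. Luk and Van de Moortel [17] constructed interactions of small polarized impulsive waves. Their data lie just below $H^{3/2}$ and have extra regularity along the wave fronts. They also describe the singularities in detail, which we do not. A related wave-elliptic model was studied in higher dimensions by Bahouri and Chemin [3].

### 1.2. Reduction of Theorem 1.1 to Theorem 1.2

We use the classical local theory [4, 5] in the following form. Smooth data have a unique smooth local solution. It continues as long as $t$ stays away from $0$, $\sigma$ and $u$ stay in compact sets, and all Sobolev norms of $(\gamma,H,u,v)$ stay bounded. (One solves (1.1) in wave coordinates, constructs the foliation from the invertibility of $-\Delta+\mathcal V$, and takes harmonic coordinates on the slices.)

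Choose $r<s-1$. For a function $f$, the sequence
$$a_\lambda[f]=\max\Big(\lambda^{-k},\ \sup_\nu\min\big((\nu/\lambda)^k,(\nu/\lambda)^r\big)\|f_\nu\|_{L^2}\Big)$$
is the least envelope of order $k$ with $\|f\|_{(0)}\le1$. For $r<\varrho<k$ it satisfies $\|\lambda^\varrho a_\lambda[f]\|_{\ell^2}\lesssim1+\|f\|_{H^\varrho}$.

*Smooth data.* Apply Lemma A.1 and Theorem 1.2 with $a_\lambda=\lambda^{-r}$. This gives $T(s,M)$ such that the corresponding $\mathcal N$ is $O(1)$ for $|t-t_0|\le T$, as long as the solution exists.

Now fix any $k$. At each such time $t_1$ we can apply Theorem 1.2 again with the envelope $a[U(t_1)]$, with constants independent of $t_1$. A bounded number of steps gives $a[U(t)]\lesssim a[U(t_0)]$ on the whole interval.

The map $u$ stays in a compact set. Indeed, its oscillation is $O(\|q\|_{L^{12/5}})$, and the mean of $\operatorname{dist}(u,i)$ changes at rate $O(\|\psi_0\|_{L^1})$. So Lemma A.1 yields
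$$a_\lambda[(\nabla u,v)(t)]\le C(s,k,M)\,a_\lambda[(\nabla u_0,v_0)].\tag{1.8}$$
This implies (1.5). By Lemma 2.1 all Sobolev norms of the metric and of $H$ are bounded as well. Hence the solution exists on all of $I$.

*Rough data.* Take the smooth approximations of Lemma A.2. By (1.8), their fields $(\nabla u,v)$ obey a fixed multiple of the envelope $a[(\nabla u_0,v_0)]$. Thus $(u,v)$ stays in a compact subset of $H^s\times H^{s-1}$. By the proof of Lemma 2.1, $(\gamma,N,\beta)$ and $H$ stay in compact subsets of $W^{1,3}$ and $L^3$, and $N\gtrsim1$.

The equations bound the time derivatives of $u,v,\gamma,H,\sigma$ in $H^{-2}$. A subsequence of these fields therefore converges in the stated spaces. Equations (1.3) determine $N,\beta,\dot\sigma$ uniquely from them, so by compactness these also converge, uniformly in time. Every product in (1.2)–(1.4) passes to the limit, and so does (1.5). $\square$

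### 1.3. Proof of Theorem 1.2

From now on, implicit constants may depend on $r,k,M$. We assume $|I|\le1/(2M)$. The proof rests on three estimates, for which we need some definitions.

*Concentration.* Define
$$[f]_b=\sup_{x,\ 0<R\le1}R^{b-1}\|f\|_{L^2(B(x,R))},\qquad m(t)=1+[U(t)]_{3/4-\varepsilon}^2 .$$

*Waves.* Let $\ell(\xi)=2^{-1/2}(1,\tilde\xi/|\tilde\xi|)$, so that $\mathcal M(\xi)\ell(\pm\xi)=\pm|\tilde\xi|\ell(\pm\xi)$. Let $\Pi_\pm(\xi)$ be the orthogonal projection onto $\ell(\pm\xi)$, with $\Pi_\pm(0)=0$, and let $\Pi_0=1-\Pi_+-\Pi_-$.

Denote by $\mathcal U_\lambda$ the six functions obtained by applying these projections to $\operatorname{Re}U_\lambda$ and $\operatorname{Im}U_\lambda$. This set is closed under conjugation. Its elements coming from $\Pi_\pm$ are *half-waves*, and the others are *zero modes*.

For $V\in\mathcal U_\lambda$ and $V'\in\mathcal U_{\lambda'}$ put
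$$F_{V,V'}(x,y)=\begin{cases}Q(V(x),V'(y))&\text{if both are half-waves,}\\V(x)\otimes V'(y)&\text{otherwise,}\end{cases}$$
$$\mathcal I(V,V')=\big\||x-y|^{\frac{\varepsilon-1}2}F_{V,V'}\big\|_{L^2_{x,y}}.$$

*Sectors.* For $\lambda^{-1}\le\theta\le1$ take a smooth, boundedly overlapping partition of unity $\{\varphi_\omega\}$ on $S^1$ at scale $\theta$, with $\varphi_\omega$ supported within $\theta$ of $\omega$. For a half-wave $V\in\mathcal U_\lambda$ of sign $\pm$, let $V_\omega=\varphi_\omega(\pm D/|D|)V$.

*Forcing.* Let
$$\mathcal F_\lambda V=\big|(\partial_t-\mathcal A_{<\lambda/64}\cdot\nabla)V\big|+\frac{|\langle(\operatorname{div}\mathcal A_{<\lambda/64})V,V\rangle|}{|V|},$$
where the quotient is $0$ when $V=0$. The matrices $\mathcal A^j$ are real and symmetric, so
$$\big|\partial_t|V|^2-\partial_j\langle\mathcal A^j_{<\lambda/64}V,V\rangle\big|\le2|V|\,\mathcal F_\lambda V.\tag{1.9}$$

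We make the bootstrap assumptions
$$\sup_I\mathcal N\le M+2,\qquad\|\mathcal I(V,V')\|_{L^2(I)}\le2C_*\min(\lambda,\lambda')^\varepsilon a_\lambda a_{\lambda'}\tag{1.10}$$
for all $V\in\mathcal U_\lambda$ and $V'\in\mathcal U_{\lambda'}$. The symbol $\lesssim_*$ allows dependence on $C_*$, while $\lesssim$ does not. Under (1.10) we prove the following.

*Non-concentration estimate:*
$$\big\|[V]_{1/2}\big\|_{L^4(I)}\lesssim_*\lambda^{\frac13+\varepsilon}a_\lambda,\qquad\int_Im^2\,dt\lesssim_*|I|^{\frac14}.\tag{1.11}$$

*Forcing estimate:* for half-waves $V\in\mathcal U_\lambda$,
$$\|\mathcal F_\lambda U_\lambda\|_{L^1L^2}+\theta\,\|\mathcal F_\lambda V_\omega\|_{L^1_t\ell^2_\omega L^2_x}\lesssim_*|I|^{\frac14}a_\lambda.\tag{1.12}$$

*Null form estimate:* if $|I|$ is small in terms of $C_*$, then
$$\|\mathcal I(V,V')\|_{L^2(I)}\lesssim\min(\lambda,\lambda')^\varepsilon a_\lambda a_{\lambda'}.\tag{1.13}$$

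These close the bootstrap. By (1.9) and (1.12), $\|U\|_{(0)}$ grows by at most $C(C_*)|I|^{1/4}$. By Lemma 2.1, the other terms of $\mathcal N$ change by $O(|I|^{1/4})$. Choose $C_*$ larger than the constant in (1.13), and then choose $T$ small. Then (1.10) holds with $M+1$ and $C_*$ in place of $M+2$ and $2C_*$.

The solution is smooth and $a_\lambda\ge\lambda^{-k}$. Hence the best constants in (1.10) depend continuously on $I$, and (1.10) holds on short intervals around $t_0$. Theorem 1.2 follows by continuity. $\square$

### 1.4. Main ideas

*Doing without Lipschitz bounds.* Energy estimates normally require $\nabla g\in L^1L^\infty$, and bounds of this strength appear in the breakdown criteria [12, 26]. Heuristically they are unavailable for $s<5/4$. A free wave packet of size $\lambda^{-1}\times\lambda^{-1/2}$, normalized in $H^s$, lasts for unit time, and (1.2) assigns to it $|H|\approx\lambda^{5/2-2s}$. We therefore estimate only the action of $\nabla g$ on waves.

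*Two-point null forms.* Parallel beams of light do not deflect each other. In (1.7) this is an algebraic fact: the leading force exerted by a wave at $y$ on a wave at $x$ contains a factor $Q(U(x),U(y))$. Related cancellations in the elliptic gauge were used by Huneau and Luk [9].

*Interaction Morawetz estimates.* We bound these null forms by a two-particle monotonicity formula, in the spirit of [6, 19]. Physical space proofs of bilinear wave estimates appear in [14, 27]. Bootstrapping bilinear estimates together with Tao's frequency envelopes follows Ifrim and Tataru [10]. The use of the Coulomb frame follows [20].

The metric does deflect waves, so at angle $\theta$ we work on $O(\theta^{-1})$ time intervals, an idea related to [2, 16, 24]. On each interval, transversality costs another $\theta^{-1}$. The square of the null form supplies $\theta^2$, which pays for both losses.

*Dispersion from the null form.* If $q(x)\wedge q(y)$ is small on a ball, then the nearly curl-free field $q$ is close to a plane wave there, and so cannot concentrate. This gives (1.11). The force involves two source waves, which gain $\lambda^{-2r}$, and one use of (1.11), which loses $\lambda^{1/3}$. Hence the condition $r>1/6$.

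### 1.5. Notations and preliminaries

The letters $\lambda,\mu,\nu,\kappa$ denote dyadic integers. The symbol of $P_\lambda$ is supported in $\lambda/2\le|\xi|\le2\lambda$, or in $|\xi|\le2$ if $\lambda=1$. Empty sums are zero. Homogeneous symbols are smoothly cut off near the origin, which does not affect nonzero lattice points. We write $\|\cdot\|_p$ for $L^p_x$ norms, $|z|$ for the distance to $0$ in $\mathbb T^2$, and $K_\mu(z)=(1+\mu|z|)^{-10}$.

If $f$ has frequency $\lesssim\lambda$, then $|f|^2\lesssim\lambda^2K_\lambda*|f|^2$. Therefore
$$K_\mu*|f|^2\lesssim(\lambda/\mu)^2K_\lambda*|f|^2\qquad(\mu\ge\lambda).\tag{1.14}$$

A *multiplier of scale $\rho$* has a symbol, possibly Hilbert space valued, with $|\nabla^jT(\xi)|\lesssim_j\rho^{-j}$ for all $j\geq0$. It satisfies
$$K_\mu*|T(D)f|^2\lesssim K_\mu*|f|^2\qquad(\mu\le\rho).\tag{1.15}$$
Indeed, the part of its kernel at distance $2^j/\rho$ has $L^2$ operator norm decaying rapidly in $2^j$.

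For $0\le b\le1$ we have $[f]_b\lesssim\|f\|_{2/b}$ and $\lambda^2K_\lambda*|f|^2\lesssim\lambda^{2b}[f]_b^2$. Thus
$$\|f_{\le\lambda}\|_\infty\lesssim\lambda^b[f]_b,\qquad\|P_\lambda(fh)\|_2\lesssim\lambda^b[f]_b\|h\|_2.\tag{1.16}$$
Splitting $h=h_{\ge\lambda/8}+h_{<\lambda/8}$ gives, for $j\ge0$ and $b,b'\in[0,1]$,
$$\|fh\|_{(j-b)}\lesssim[f]_b\|h\|_{(j)}+[h]_{b'}\|f\|_{(j+b'-b)}.\tag{1.17}$$

Finally, for smooth $\Phi$, bounded $f$ and $j\ge0$ we have the Moser estimate
$$\|\Phi(f)\|_{(j)}\lesssim1+\|f\|_{(j)}.\tag{1.18}$$
It follows by summing the standard bound $\|P_\lambda(\Phi(f_{\le\nu})-\Phi(f_{<\nu}))\|_2\lesssim_n\min(1,\nu/\lambda)^n\|f_\nu\|_2$ over $\nu$.

## 2. Bounds on the metric and the connection

In this section we assume only $\mathcal N\le M+2$.

### 2.1. The elliptic system

Put $G=(\gamma,N,\beta)$ and $W=(\nabla G,H,A_1,A_2)$. We use the following generic symbols.

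- $\Phi(G)$ is a polynomial in $N,\beta,e^{\pm\gamma}$ with coefficients smooth in $(t,\sigma)$.
- $\mathcal E$ is a sum of terms $\Phi(G)WW$ and $\Phi(G)$.
- $\mathcal K$ is a multiplier homogeneous of degree $-1$.

Taking the divergence of the shift equation, and using (1.2) and the lapse equation, we find
$$\begin{gathered}\Delta\tilde\beta=-2c\operatorname{Re}(\bar pq)+\mathcal E,\qquad\Delta c=c\big(\tfrac32|p|^2+\tfrac12|q|^2\big)+\mathcal E,\\ \tilde\nabla\cdot Z=c|p|^2+\mathcal E,\qquad\tilde\nabla\wedge Z=\mathcal E.\end{gathered}\tag{2.1}$$
Contracting the curvature equation in (1.6) with $\partial_t-\beta\cdot\nabla$ gives
$$(\partial_t-\beta\cdot\nabla)A_j-A_k\partial_j\beta^k-\partial_jA_\perp=2c\operatorname{Im}(\bar p\psi_j).\tag{2.2}$$
Since $\partial_jA_j=0$, we have $\partial_j(\beta\cdot\nabla A_j)=\partial_k(A_j\partial_j\beta^k-A_k\operatorname{div}\beta)$. Hence
$$\begin{gathered}\nabla\wedge(cA)=2c\operatorname{Im}(\bar\psi_1\psi_2)+\mathcal E,\qquad\partial_j(cA_j)=\mathcal E,\\ \partial_j\partial_jA_\perp=-\partial_j\big(2c\operatorname{Im}(\bar p\psi_j)+\mathcal E\big).\end{gathered}\tag{2.3}$$
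The divergence is elliptic on trace-free symmetric tensors. So, schematically, with $\bar W$ the mean of $W$,
$$W=\bar W+\mathcal K\mathcal S,\qquad\mathcal S=\Phi(G)UU+\mathcal E.\tag{2.4}$$

**Lemma 2.1.** *We have $N\approx c\approx1$ and $\|G\|_\infty+\|W\|_3\lesssim1$. Moreover,*
$$\|W\|_{(1/6)}\lesssim1,\qquad\|W\|_{(1/4)}\lesssim m^{\frac12},\qquad[W]_{1/2-2\varepsilon}\lesssim m,\tag{2.5}$$
$$\|\Pi_0U_\lambda\|_2\lesssim\min(\lambda^{-\frac13},m\lambda^{-\frac12})\,a_\lambda.\tag{2.6}$$
*On $I$ the quantities $\sigma,\bar H,\bar A$ vary by $O(|I|)$, and $\gamma$ varies by $O(|I|^{1/4})$ in $L^\infty$.*

*Proof.* **Step 1.** Since $r>1/6$, $|U|^2$ is bounded in $L^{p_0}$ for some $p_0\in(\frac65,\frac32)$. The constraints bound $H$ in $W^{1,p_0}\subset L^3$, and then $\gamma$ in $W^{2,p_0}$. Likewise $A$ is bounded in $W^{1,p_0}$. The maximum principle gives $N\le2/t^2$. So $N$ is bounded in $W^{2,p_0}$, and then so is $\beta$.

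For the lower bound on $N$, write
$$-\Delta\log N=|\nabla\log N|^2+e^{2\gamma}N^{-1}-\mathcal V .$$
Integration gives $\int N^{-1}\lesssim1$. By Jensen's inequality the mean of $\log N$ is bounded below. Representing $\log N$ with a nonnegative Green function $\mathcal G$, we get $\log N\ge-C-\mathcal G*\mathcal V\ge-C'$.

Taking means in (1.3), (1.4) and (2.2) bounds the time derivatives of $\sigma,\bar H,\bar A$. Also $\|\partial_t\gamma\|_2\lesssim1$, and $\|f\|_\infty\lesssim\|f\|_2^{1/4}\|f\|_{W^{1,3}}^{3/4}$. This proves the last assertion.

**Step 2.** Let $X=1+\|W\|_{(0)}$. By (1.18) and (1.17) with $(b,b')=(0,1)$,
$$\|\Phi(G)U\|_{(0)}+\|\Phi(G)W\|_{(0)}\lesssim X.$$
We have $[U]_{5/6}+[W]_{2/3}\lesssim1$. So (1.17) with $b=b'=5/6$, inserted in (2.4), gives $\|W\|_{(1/6)}\lesssim X$.

For any $\Lambda\geq1$ we also have $\|W\|_{(0)}\lesssim\Lambda^{-1/6}\|W\|_{(1/6)}+\Lambda^k\|W\|_2$. Taking $\Lambda$ large gives $X\lesssim1$, which proves the first bound in (2.5). The second follows by taking $b=b'=3/4$ instead.

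**Step 3.** On balls of radius $R$ we have $\|\mathcal S\|_{L^1(B_R)}\lesssim mR^{1/2+2\varepsilon}$. Hence $\|W_\mu\|_\infty\lesssim m\mu^{1/2-2\varepsilon}$ and $\|W_\mu\|_{L^1(B_R)}\lesssim m\mu^{-1}R^{1/2+2\varepsilon}$. It follows that
$$\|W_\mu\|_{L^2(B_R)}\lesssim m\min\big(R\mu^{\frac12-2\varepsilon},(R/\mu)^{\frac14+\varepsilon}\big).$$
Summing in $\mu$ proves the third bound in (2.5).

Finally, $\Pi_0U$ is the mean of $U$ plus $\mathcal K(\nabla\wedge\psi)$, and $\nabla\wedge\psi=-iA\wedge\psi$. Apply (1.17) to $A\psi$ with $(b,b')=(\frac23,\frac56)$ and with $(b,b')=(\frac12,\frac34)$. This gives (2.6). $\square$

In particular, for $f=c$ or $f=\beta$,
$$\|f_{\ge\mu/64}\|_\infty\lesssim m\mu^{-\frac12-2\varepsilon},\qquad|f(x)-f(y)|\lesssim m|x-y|^{\frac12}.\tag{2.7}$$

### 2.2. The quadratic part of the coefficients

The matrix $\mathcal A$ is linear in $(\beta,c)$. Apart from the last term on each line of (1.7), $B$ is linear in $(\nabla\beta,\nabla c,Z,cA,A_\perp)$. In (2.1) and (2.3), each explicit source has the form $c\,\mathsf S(U,U)$, where $\mathsf S$ is a quadratic form in $(\operatorname{Re}U,\operatorname{Im}U)$ independent of $x$.

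Solve these equations with each such source replaced by $P_\mu(c_{<\mu/64}\mathsf S(U,U))$ and with $\mathcal E$ omitted. Call the resulting coefficients $\mathcal A^\sharp_\mu$ and $B^\sharp_\mu$. Define the remainders by
$$P_\mu\mathcal A=\mathcal A^\sharp_\mu+\mathcal A^\flat_\mu,\qquad P_\mu B=B^\sharp_\mu+B^\flat_\mu.$$

**Lemma 2.2.** *The remainders satisfy*
$$\|(\mu\mathcal A^\flat_\mu,B^\flat_\mu)\|_\infty\lesssim m^2\mu^{-\varepsilon},\qquad\|(\mu\mathcal A^\flat_\mu,B^\flat_\mu)\|_2\lesssim m^{\frac32}\mu^{-\frac34}a_\mu .$$

*Proof.* The means, and the last terms of (1.7), are covered by Lemma 2.1. The remaining contributions have the form $\mathcal KP_\mu f$, with $f=\mathcal E$ or $f=c_{\ge\mu/64}\mathsf S(U,U)$. So it suffices to show
$$\|P_\mu f\|_\infty\lesssim m^2\mu^{1-\varepsilon},\qquad\|P_\mu f\|_2\lesssim m^{\frac32}\mu^{\frac14}a_\mu .$$

For $f=\mathcal E$, the first bound follows from $[W]_{1/2-2\varepsilon}\lesssim m$. For the second, note that $\|\Phi(G)W\|_{(1/4)}\lesssim m^{1/2}$, and apply (1.17) with $j=\frac14$ and $b=b'=\frac12$.

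For the other $f$, the first bound follows from (2.7) and $\mu^2K_\mu*|U|^2\lesssim m\mu^{3/2}$. For the second, split $U=U_{<\mu}+U_{\ge\mu}$. By (1.16),
$$\|P_\mu f\|_2\lesssim\|c_{\ge\mu/64}\|_\infty\,\mu^{\frac34}m^{\frac12}a_\mu+\|c_{\ge\mu/64}\|_2\,\mu^{\frac32}m .$$
Now use (2.7) and $\|c\|_{(5/4)}\lesssim m^{1/2}$. $\square$

## 3. The non-concentration estimate (1.11)

**Lemma 3.1.** *Let $f:\mathbb T^2\to\mathbb R^2$ have frequency $\lesssim\lambda$ and satisfy $\tilde\nabla\wedge f=0$. Then*
$$[f]_{1/2}^2\lesssim\lambda^{\frac23}\|f\|_2^2+\lambda^{\frac{2+\varepsilon}3}\big\||x-y|^{\frac{\varepsilon-1}2}f(x)\wedge f(y)\big\|_{L^2_{x,y}}.$$

*Proof.* Let $\rho=\lambda^{2/3}$. Only balls $B(x_0,R)$ with $R\le\rho^{-1}$ need an argument. Put $K=K_\rho(\cdot-x_0)$. Let $e_1\ge e_2$ be the eigenvalues of the matrix $\int Kf\otimes f$, and let $\tau$ be a unit eigenvector for $e_2$.

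The curl condition gives $(\tau\cdot\tilde\nabla)f=\tilde\nabla(\tau\cdot f)$. So (1.15) yields $\int K|(\tau\cdot\tilde\nabla)f|^2\lesssim\lambda^2e_2$. Apply the one-dimensional Sobolev inequality on segments of length $\approx\rho^{-1}$ in the direction $\tau\cdot\tilde\nabla$, and integrate in the transverse variable. This gives
$$R^{-1}\int_{B(x_0,R)}|f|^2\lesssim\rho e_1+\lambda(e_1e_2)^{\frac12}.$$
Next, $K(x)K(y)\lesssim K_\rho(x-y)\lesssim(\rho|x-y|)^{\varepsilon-1}$. Therefore
$$e_1e_2=\frac12\iint K(x)K(y)\,|f(x)\wedge f(y)|^2\lesssim\rho^{\varepsilon-1}\iint|x-y|^{\varepsilon-1}|f(x)\wedge f(y)|^2 .$$
The two displays give the claim. $\square$

Let $V\in\mathcal U_\lambda$ be a half-wave. The real and imaginary parts of its $q$ component satisfy the hypotheses of the lemma. Its $p$ component is obtained from its $q$ component by convolution with a kernel bounded in $L^1$. Thus
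$$[V]_{1/2}^2\lesssim\lambda^{\frac23}a_\lambda^2+\lambda^{\frac{2+\varepsilon}3}\big(\mathcal I(V,V)+\mathcal I(V,\bar V)\big),$$
and (1.10) gives the first bound in (1.11). For a zero mode, (2.6) gives $[V]_{1/2}\lesssim\|V\|_4\lesssim\lambda^{1/6}a_\lambda$.

For the second bound, use $[f]_{3/4-\varepsilon}\le[f]_{1/2}^{1/2+2\varepsilon}\|f\|_2^{1/2-2\varepsilon}$. Then
$$\big\|[U]_{3/4-\varepsilon}\big\|_{L^4(I)}\lesssim_*|I|^{\frac1{16}}\sum_\lambda\lambda^{(\frac13+\varepsilon)(\frac12+2\varepsilon)-r}.$$
The sum converges because $r=\frac16+4\varepsilon$. This proves (1.11).

## 4. The forcing estimate (1.12)

### 4.1. Null structure

**Lemma 4.1.** *Let $L$ be a multilinear form on $\mathbb R^3$ whose arguments are divided into two nonempty groups. Suppose that $L(X,\dots,X)=0$ for every $X=(p,q)$ with $p^2=|q|^2$. Then $L$ is a sum of terms, each having as a factor a component of $Q(X,X')$, where $X$ and $X'$ are arguments from different groups.*

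*Proof.* Work modulo such sums. If we exchange two arguments from different groups, a form changes by a form that is antisymmetric in these two arguments. This difference is a sum of multiples of components of $X\wedge X'$, which are components of $Q$. Such exchanges generate all permutations, so every form is congruent to its symmetrization.

The polynomial $L(X,\dots,X)$ vanishes on the cone, so it is divisible by $p^2-|q|^2$. Hence $L$ has the same symmetrization as a form with the factor $pp'-q\cdot q'$, where $(p,q)$ and $(p',q')$ are from different groups. $\square$

The resulting identities remain valid for complex arguments.

Expand the sources of $\mathcal A^\sharp_\mu$ and $B^\sharp_\mu$ into products of $V_1\in\mathcal U_{\nu_1}$ and $V_2\in\mathcal U_{\nu_2}$. Only pairs with
$$\max(\nu_1,\nu_2)\approx\mu\qquad\text{or}\qquad\nu_1\approx\nu_2\gtrsim\mu$$
contribute. Call the set of these pairs $\Gamma_\mu$. For $V\in\mathcal U_\kappa$ and a multiplier $T$ acting componentwise, define
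$$\mathcal T_\mu(T,V)(x)=\mu\sum_{\Gamma_\mu}\int K_\mu(x-y)\,|T(D_x)F_{V,V_1}(x,y)|\,|V_2(y)|\,dy .$$

We now show that this quantity dominates all the main terms. In Lemma 4.1, the arguments evaluated at $x$ form one group and those evaluated at $y$ form the other. No cancellation is needed when $V$ is a zero mode, since $F_{V,V_1}$ is then the full tensor product.

**(a) The term $B^\sharp_\mu V$.** Each component is a sum of integrals in $y$ of the following product: a kernel $O(\mu K_\mu(x-y))$, the bounded factor $c_{<\mu/64}(y)$, and a trilinear form in $V(x),V_1(y),V_2(y)$.

Write $V=(V_p,V_q)$, and set both source arguments equal to a real vector $(p,q)$. By (1.7) and (2.1), the gravitational forms in the $p$ equation and the $q$ equation are, respectively,
$$p^2V_q-pq\,V_p\qquad\text{and}\qquad L_0=\big(\tfrac32p^2+\tfrac12|q|^2\big)V_p-2p\,q\cdot V_q .$$
At $V=(p,q)$ they equal $0$ and $\frac32p(p^2-|q|^2)$. The sources in (2.3) are antisymmetric in $(\operatorname{Re}U,\operatorname{Im}U)$, so the connection forms also vanish on the diagonal. Lemma 4.1 gives
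$$|B_\mu^\sharp V|\lesssim\mathcal T_\mu(1,V).\tag{4.1}$$

**(b) The term $\mathcal A^\sharp_\mu\cdot\nabla V$.** For a half-wave $V$ and any constants $\beta',c'$,
$$(\beta'\cdot\xi+c'\mathcal M(\xi))\hat V(\xi)=\pm\sqrt2\,|\tilde\xi|\,\ell(\pm\xi)\,\big(c'\hat V_p+\tilde\beta'\cdot\hat V_q\big).\tag{4.2}$$
Inserting the sources of $c$ and $\tilde\beta$ in the last factor produces $L_0$ again. The kernel of $\Delta^{-1}P_\mu$ is $O(K_\mu)$. So, for a multiplier $T$ of scale $\kappa$,
$$|\mathcal A^\sharp_\mu\cdot\nabla V|\lesssim(\kappa/\mu)\,\mathcal T_\mu(T,V).\tag{4.3}$$
A further multiplier in the variable $\xi$ of (4.2) is simply absorbed into $T$, which then has the smaller of the two scales.

**(c) The term $\langle(\operatorname{div}\mathcal A^\sharp_\mu)V,V\rangle$.** Here the forms are quadrilinear in $V(x),\bar V(x),V_1(y),V_2(y)$. On the diagonal they equal
$$-2pq_j(p^2+|q|^2)+\big(\tfrac32p^2+\tfrac12|q|^2\big)2pq_j=pq_j(p^2-|q|^2).$$
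Thus, for any $\mathbb C^3$ valued function $Y$,
$$\frac{|\langle(\operatorname{div}\mathcal A^\sharp_\mu)Y,Y\rangle|}{|Y|}(x)\lesssim\mu\sum_{\Gamma_\mu}\int K_\mu(x-y)\,|Q(Y(x),V_1(y))|\,|V_2(y)|\,dy.\tag{4.4}$$

### 4.2. The trilinear estimate

Set $a_{\mu,\kappa}=a_\kappa$ for $\kappa\ge\mu$, and $a_{\mu,\kappa}=(\kappa/\mu)^{1/4-r}a_\mu$ for $\kappa<\mu$.

**Lemma 4.2.** *If $V\in\mathcal U_\kappa$ and $T$ has scale $\rho\geq1$, then*
$$\|\mathcal T_\mu(T,V)\|_{L^1L^2}\lesssim_*|I|^{\frac14}\max\Big(1,\frac{\min(\mu,\kappa)}\rho\Big)^{\frac12}\mu^{-\varepsilon}a_{\mu,\kappa}.$$

*Proof.* Fix a pair in $\Gamma_\mu$. Let $F=F_{V,V_1}$, $\kappa_0=\min(\mu,\kappa,\nu_1)$ and $\kappa_1=\min(\kappa_0,\rho)$. Apply (1.14) in $x$ or in $y$, and then (1.15):
$$\begin{aligned}\iint K_\mu(x-y)|TF|^2&\lesssim\Big(\frac{\kappa_0}\mu\Big)^2\iint K_{\kappa_1}(x-y)|F|^2\\ &\lesssim\mu^{\varepsilon-1}\frac{\kappa_0}\mu\max\Big(1,\frac{\kappa_0}\rho\Big)\mathcal I(V,V_1)^2 .\end{aligned}$$
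Similarly, $K_\mu*|V_2|^2\lesssim\mu^{-1}\min(1,\nu_2/\mu)[V_2]_{1/2}^2$. By Cauchy–Schwarz in $y$, the contribution of this pair has $L^2_x$ norm
$$\lesssim\mu^{\frac\varepsilon2}\max(1,\kappa_0/\rho)^{\frac12}(\kappa_0/\mu)^{\frac12}\min(1,\nu_2/\mu)^{\frac12}\,\mathcal I(V,V_1)\,[V_2]_{1/2}.$$
Integrate in time using (1.10), (1.11) and Hölder's inequality, which supplies $|I|^{1/4}$. It remains to bound
$$\sum_{\Gamma_\mu}\max(\nu_1,\nu_2)^{3\varepsilon}\,\nu_2^{\frac13}\,a_\kappa a_{\nu_1}a_{\nu_2}\,(\kappa_0/\mu)^{\frac12}\min(1,\nu_2/\mu)^{\frac12}.$$

Note that $(\kappa_0/\mu)^{1/2}\le\min(1,\kappa/\mu)^{1/4}\min(1,\nu_1/\mu)^{1/4}$. If $\kappa\ge\mu$, use $a_{\nu_j}\lesssim\nu_j^{-r}$ for both sources. If $\kappa<\mu$, use $a_\nu\lesssim a_\mu\mu^r\nu^{-r}$ for the larger source frequency, and $a_\nu\lesssim\nu^{-r}$ for the other two frequencies. In both cases the sum is
$$\lesssim a_{\mu,\kappa}\sum_{\Gamma_\mu}\max(\nu_1,\nu_2)^{3\varepsilon}\nu_1^{-r}\nu_2^{\frac13-r}\min\Big(1,\frac{\nu_1}\mu\Big)^{\frac14}\min\Big(1,\frac{\nu_2}\mu\Big)^{\frac12}\lesssim\mu^{-5\varepsilon}a_{\mu,\kappa}.$$
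Here we used $r<\frac14$ and $\frac13+3\varepsilon-2r=-5\varepsilon$. $\square$

### 4.3. Proof of (1.12)

We treat the two terms of (1.12) together. For the first, let $S=P_\lambda$, $\theta=1$ and $U'=U$. For the second, let $S$ be the $\ell^2_\omega$ valued multiplier $(\varphi_\omega(\pm D/|D|)\Pi_\pm P_\lambda)_\omega$, and let $U'$ be $\operatorname{Re}U$ or $\operatorname{Im}U$.

In both cases $S$ has scale $\rho=\theta\lambda$ and commutes with $\mathcal M(D)$. Writing $(BU)'$ for the corresponding part of $BU$, we have
$$\begin{aligned}(\partial_t-\mathcal A_{<\lambda/64}\cdot\nabla)SU'={}&(\partial_tS)U'+S\big(\mathcal A_{\ge\lambda/64}\cdot\nabla U'+(BU)'\big)\\ &+[S,\mathcal A_{<\lambda/64}\cdot\nabla]U'.\end{aligned}\tag{4.5}$$
The first term is $O(a_\lambda)$ in $L^\infty L^2$, since $\dot\sigma$ is bounded.

**The second term.** Let $V\in\mathcal U_\kappa$. By Lemma 2.2 and the bound $\|V\|_\infty\lesssim m^{1/2}\kappa^{3/4-\varepsilon}$,
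$$\|B^\flat_\mu V\|_2+(\mu/\kappa)\|\mathcal A^\flat_\mu\cdot\nabla V\|_2\lesssim m^2\mu^{-\varepsilon}a_{\mu,\kappa}.$$
Combine this with (1.11), (4.1), (4.3) and Lemma 4.2 to get
$$\|B_\mu V\|_{L^1L^2}+(\mu/\kappa)\|\mathcal A_\mu\cdot\nabla V\|_{L^1L^2}\lesssim_*|I|^{\frac14}\mu^{-\varepsilon}a_{\mu,\kappa}.$$
Only frequencies with $\max(\mu,\kappa)\gtrsim\lambda$ contribute to (4.5). In the $\mathcal A$ term we also have $\kappa\lesssim\mu$. The required bound follows from
$$\sum_{\max(\mu,\kappa)\gtrsim\lambda}\mu^{-\varepsilon}a_{\mu,\kappa}\lesssim a_\lambda.$$

**The commutator.** Here $\mu<\lambda/64$, and only $V\in\mathcal U_\kappa$ with $\kappa\approx\lambda$ contribute. We claim that
$$\|[S,\mathcal A_\mu\cdot\nabla]V\|_{L^1L^2}\lesssim_*|I|^{\frac14}\theta^{-1}\mu^{-\varepsilon}a_\lambda.\tag{4.6}$$

If $\mu>\rho$, estimate the two halves of the commutator separately. The operator $S$ is bounded on $L^2$, and on $V$ it acts as a family of scalar multipliers. So (4.3), Lemma 4.2 and Lemma 2.2 give (4.6) with the factor $(\lambda/\mu)(\mu/\rho)^{1/2}$, which is at most $\theta^{-1}$.

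If $\mu\le\rho$, the commutator has the bilinear symbol
$$i\big(S(\xi+\eta)-S(\xi)\big)\big(\hat\beta_\mu(\eta)\cdot\xi+\hat c_\mu(\eta)\mathcal M(\xi)\big).$$
Multiply the first factor by a cutoff equal to $1$ for $|\eta|\le2\mu$, and expand it in a Fourier series in $\eta$. For such $\eta$ this gives
$$S(\xi+\eta)-S(\xi)=\frac\mu\rho\sum_{n\in\mathbb Z^2}(1+|n|)^{-20}e^{i\eta\cdot n/(4\mu)}S_n(\xi),$$
where the $S_n$ have scale $\rho$ uniformly in $n$.

The exponential translates the coefficient by $n/(4\mu)$. This changes the bound $K_\mu$ on its kernel by a factor of at most $(1+|n|)^{10}$. The multiplier $S_n$ is absorbed as explained after (4.3). Lemmas 4.2 and 2.2 then give (4.6), with the factor $(\mu/\rho)(\lambda/\mu)=\theta^{-1}$. Finally, (4.6) is summable in $\mu$.

**The divergence term in $\mathcal F_\lambda$.** By Lemma 2.2, the remainders $\mathcal A^\flat_\mu$ contribute $O(m^2a_\lambda)$ in $L^2_x$. For $\mathcal A^\sharp_\mu$, use (4.4) with $Y=U_\lambda$ or $Y=V_\omega$.

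Scalar multipliers in $x$ commute with $Q(\cdot,V_1(y))$. So by Minkowski's inequality, the $\ell^2_\omega$ norm of the right side of (4.4) is bounded by $\sum_{V\in\mathcal U_\lambda}\mathcal T_\mu(T,V)$, with $T$ of scale $\rho$. Lemma 4.2 bounds the sum over $\mu$ by $C(C_*)|I|^{1/4}\theta^{-1/2}a_\lambda$. This proves (1.12).

## 5. The null form estimate (1.13)

Let $V\in\mathcal U_\lambda$, $V'\in\mathcal U_{\lambda'}$ and $\kappa=\min(\lambda,\lambda')$. By Bernstein's inequality,
$$\mathcal I(V,V')\lesssim\kappa^{\frac12}\|V\|_2\|V'\|_2.$$
This proves (1.13) for bounded $\kappa$. If one of the two functions is a zero mode, it gives $\mathcal I(V,V')\lesssim ma_\lambda a_{\lambda'}$ by (2.6), which suffices by (1.11).

So we may assume that both are half-waves and that $\kappa$ is large. For $\kappa^{-1}\le\theta\le1$ and an interval $J\subset I$, write
$$R=(\theta\kappa)^{-1},\qquad w_R(z)=(R^2+|z|^2)^{\frac{\varepsilon-1}2},$$
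$$\|V_\omega\|_J=\|V_\omega\|_{L^\infty(J;L^2)}+\|\mathcal F_\lambda V_\omega\|_{L^1(J;L^2)},$$
and define $\|V'_{\omega'}\|_J$ in the same way with $\lambda'$.

### 5.1. An interaction Morawetz estimate

**Lemma 5.1.** *There is $L\geq10$, independent of $C_*$, with the following property. If $|\omega-\omega'|\ge L\theta/2$ and $\int_Jm^2\,dt\le\theta$, then*
$$\theta\int_J\iint w_R(x-y)\,|V_\omega(x)|^2\,|V'_{\omega'}(y)|^2\,dx\,dy\,dt\lesssim\|V_\omega\|_J^2\,\|V'_{\omega'}\|_J^2 .$$

*Proof.* Write $Y=V_\omega$ and $Y'=V'_{\omega'}$. Let $\mathcal J(t)$ be the double integral on the left. Constants in this proof do not depend on $L$.

Put $\mathbf n(\omega)=\sigma^{-1}\omega/|\tilde\omega|$ and $\mathbf d=\mathbf n(\omega)-\mathbf n(\omega')$. Then $|\mathbf d|\approx|\omega-\omega'|$ and $|\partial_t\mathbf d|\lesssim|\mathbf d|$. Take a cutoff $\chi_0$ equal to $1$ on $|z|\le1$ and supported in $|z|\le2$. Define on $\mathbb T^2$
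$$\phi(t,z)=\chi_0(z)\,\frac{\mathbf d}{|\mathbf d|}\cdot\nabla(R^2+|z|^2)^{\frac{1+\varepsilon}2}.$$
The Hessian of $(R^2+|z|^2)^{(1+\varepsilon)/2}$ lies between $\varepsilon w_R$ and $2w_R$. Hence
$$|\phi|+|\partial_t\phi|\lesssim1,\qquad|\nabla\phi|\lesssim w_R,\qquad\mathbf d\cdot\nabla\phi\ge\varepsilon|\mathbf d|w_R-C.\tag{5.1}$$

Next we compute the flux $\mathbf j^l=\langle\mathcal A^l_{<\lambda/64}Y,Y\rangle$ in (1.9). Let $Y^\perp$ be the component of $Y$ orthogonal to $\ell(\omega)$. Then
$$\mathbf j=\big(\beta_{<\lambda/64}+c_{<\lambda/64}\,\mathbf n(\omega)\big)|Y|^2+O(|Y||Y^\perp|).$$
The Fourier transform of $Y$ is parallel to $\ell(\zeta)$ for some $\zeta$ within $\theta$ of $\omega$. So $Y^\perp=\theta T(D)Y$, where $T$ has scale $\theta\lambda\ge R^{-1}$. The proof of (1.15) applies to the weight $w_R$ and gives
$$w_R*|Y^\perp|^2\lesssim\theta^2\,w_R*|Y|^2.\tag{5.2}$$
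The same statements hold for $Y'$ and its flux $\mathbf j'$.

Since $R\ge\kappa^{-1}$, the bounds (2.7) show that the leading velocities of $Y$ at $x$ and of $Y'$ at $y$ differ by
$$c(x)\,\mathbf d+O\big(m(R+|x-y|)^{\frac12}\big).$$
The error here is controlled by
$$w_R(z)\,m(R+|z|)^{\frac12}\lesssim\theta w_R(z)+\theta^{-1}m^2.\tag{5.3}$$

Now let $\mathfrak M(t)=\iint\phi(t,x-y)|Y(x)|^2|Y'(y)|^2\,dx\,dy$. By (1.9), its derivative is
$$-\iint\nabla\phi(x-y)\cdot\big(\mathbf j(x)|Y'(y)|^2-|Y(x)|^2\mathbf j'(y)\big)\,dx\,dy$$
plus terms containing $\partial_t\phi$ or the forcing. Using (5.1)–(5.3), we obtain for some $c_1>0$
$$\begin{aligned}\frac{d\mathfrak M}{dt}+(c_1L-C)\theta\mathcal J\lesssim{}&\theta^{-1}m^2\|Y\|_2^2\|Y'\|_2^2\\ &+\|\mathcal F_\lambda Y\|_2\|Y\|_2\|Y'\|_2^2+\|\mathcal F_{\lambda'}Y'\|_2\|Y'\|_2\|Y\|_2^2 .\end{aligned}$$
Choose $L$ so that $c_1L-C\ge1$. Integrate over $J$, and use $|\mathfrak M|\lesssim\|Y\|_2^2\|Y'\|_2^2$. $\square$

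### 5.2. Angular decomposition

Let $\xi,\xi'$ be the frequencies of $V,V'$. Put $\zeta=\pm\xi/|\xi|$ and $\zeta'=\pm'\xi'/|\xi'|$, with the signs of the two half-waves. Take a smooth partition of unity
$$1=\sum_\theta\chi_\theta(|\zeta-\zeta'|)$$
over dyadic $\theta\in[\theta_*,1]$, where $\theta_*\approx\kappa^{-1/3}$. We require $\chi_\theta$ to be supported in $[L\theta,4L\theta]$ for $\theta>\theta_*$, and $\chi_{\theta_*}$ to be supported in $[0,4L\theta_*]$.

Inserting sectors of width $\theta$, we obtain
$$F_{V,V'}=\sum_\theta\sum_{\omega,\omega'}F_{\theta,\omega,\omega'},\qquad F_{\theta,\omega,\omega'}=\chi_\theta(D_x,D_y)\,Q\big(V_\omega(x),V'_{\omega'}(y)\big).$$
Each $\omega$ occurs with $O(1)$ values of $\omega'$, and conversely. For $\theta>\theta_*$ we have $|\omega-\omega'|\ge L\theta/2$.

The function $Q(\ell(\zeta),\ell(\zeta'))$ is smooth and vanishes at $\zeta=\zeta'$. Thus $F_{\theta,\omega,\omega'}$ is obtained from $V_\omega\otimes V'_{\omega'}$ by a multiplier of size $O(\theta)$, smooth on the scales of the product of the two sectors.

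Its kernel is bounded by $C\theta\,k(x)k'(y)$. Here $k$ is a rapidly decaying bump of integral one, adapted to a $\lambda^{-1}\times(\theta\lambda)^{-1}$ rectangle, and $k'$ is the analogous bump for $\lambda'$. The longer of the two rectangles has length $R$.

The average of $|\cdot|^{\varepsilon-1}$ over a segment of length $R$ centered at $z$ is $O(w_R(z))$. So Cauchy–Schwarz gives
$$\iint|x-y|^{\varepsilon-1}|F_{\theta,\omega,\omega'}|^2\lesssim\theta^2\iint w_R(x-y)|V_\omega(x)|^2|V'_{\omega'}(y)|^2.\tag{5.4}$$
Let $\mathcal I_\theta(t)$ be the sum over $\omega,\omega'$ of the square roots of the left side. Then $\mathcal I(V,V')\le\sum_\theta\mathcal I_\theta$.

**The smallest angle.** We have $w_R\le\theta\kappa$. Hence (5.4) and Cauchy–Schwarz in $\omega$ give
$$\mathcal I_{\theta_*}\lesssim(\theta_*^3\kappa)^{\frac12}\|V\|_2\|V'\|_2\lesssim a_\lambda a_{\lambda'}.$$

**Larger angles.** For $\theta>\theta_*$ define
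$$h(t)=m^2+\frac\theta{a_\lambda}\|\mathcal F_\lambda V_\omega\|_{\ell^2_\omega L^2_x}+\frac\theta{a_{\lambda'}}\|\mathcal F_{\lambda'}V'_{\omega'}\|_{\ell^2_{\omega'}L^2_x}.$$
By (1.11) and (1.12), $\int_Ih\le1$ once $|I|$ is small in terms of $C_*$. Divide $I$ into $O(\theta^{-1})$ intervals $J$ with $\int_Jh\le\theta$. If $t_J$ is an endpoint of $J$, then (1.9) and Minkowski's inequality give
$$\Big(\sum_\omega\|V_\omega\|_J^2\Big)^{\frac12}\lesssim\|V(t_J)\|_2+\frac{a_\lambda}\theta\int_Jh\,dt\lesssim a_\lambda ,$$
and similarly for $V'$. By (5.4), Lemma 5.1 and Cauchy–Schwarz,
$$\|\mathcal I_\theta\|_{L^2(J)}\lesssim\theta^{\frac12}\sum_{\omega,\omega'}\|V_\omega\|_J\|V'_{\omega'}\|_J\lesssim\theta^{\frac12}a_\lambda a_{\lambda'}.$$
Summing the squares over the $O(\theta^{-1})$ intervals yields $\|\mathcal I_\theta\|_{L^2(I)}\lesssim a_\lambda a_{\lambda'}$.

There are $O(\log\kappa)$ angles, and none of the constants depends on $C_*$. This proves (1.13) and completes the proof of Theorem 1.2.

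## Appendix A. Initial data

**Lemma A.1.** *Let $a$ be an envelope. Suppose that at a given time $a_1$, $|t|^{\pm1}$, $|\sigma|$, $|\bar H|$ and $\|\gamma\|_\infty$ are $O(1)$ for a smooth solution, and that $u$ takes values in a fixed compact set. Then $\|(\nabla u,v)\|_{(0)}\lesssim1$ if and only if $|\bar A|+\|U\|_{(0)}\lesssim1$.*

*Proof.* Assume the first bound. By (1.17) and (1.18), the field $\nabla\operatorname{Re}u/\operatorname{Im}u$ is bounded in $\|\cdot\|_{(0)}$. So are its Hodge components $A$ and $\nabla\chi$. In particular $\bar A$ and the oscillation of $\chi$ are bounded.

Another application of (1.17) and (1.18) gives $\|(e^\gamma p,q)\|_{(0)}\lesssim1$. Hence $\|U\|_{(0)}\lesssim1+\|W\|_{(0)}$, and $U$ has the Lebesgue bound used in Step 1 of Lemma 2.1. These facts are all that Step 2 of that lemma needs to give $\|W\|_{(0)}\lesssim1$. So $\|U\|_{(0)}\lesssim1$.

Conversely, assume the second bound. The bounded function $\Theta=(u,e^{i\chi})$ satisfies $\nabla\Theta=\Phi(\Theta)(q,A)$, with $\Phi$ smooth and the right side real linear in $(q,A)$. Lemma 2.1, (1.18) and (1.17) with $(b,b')=(0,\frac56)$ give $\|\Theta\|_{(1)}\lesssim1+\|\Theta\|_{(5/6)}$. The last term is absorbed as in Step 2 of Lemma 2.1. Finally, apply (1.17) to $v=\sqrt2(\operatorname{Im}u)e^{\gamma-i\chi}p$. $\square$

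**Lemma A.2.** *Let $s>7/6$, and let $\sigma$, $\bar H$ and $(u,v)\in H^s\times H^{s-1}$ be given. Assume that $\int\langle v,\partial_ju\rangle\,dx=0$ for $j=1,2$, and that $(\bar H,\nabla u,v)\ne0$. Then (1.2) has a solution $(\gamma,H)\in W^{2,6/5}\times W^{1,6/5}$. Moreover, every $H^s$ data set is a limit of smooth data sets with $a[(\nabla u_n,v_n)]\lesssim a[(\nabla u,v)]$.*

*Proof.* The momentum constraint is a Cauchy–Riemann system whose source has mean zero, so it determines $H$. Put $f=|H|^2+|v|^2$ and $f'=|\nabla u|^2$. The second constraint is the Euler–Lagrange equation of the strictly convex functional
$$\int|\nabla\gamma|^2+\tfrac14t^2e^{2\gamma}+\tfrac12fe^{-2\gamma}-f'\gamma .$$
Since $f,f'\in L^{6/5}$ and $\int(f+f')>0$, the Poincaré and Jensen inequalities show that it is coercive on $H^1$. Its minimizer has $e^{\pm2\gamma}\in L^p$ for all $p<\infty$. By elliptic regularity the minimizer is bounded, and hence lies in $W^{2,6/5}$.

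For the approximation, convolve $u$ and $v$ with a nonnegative mollifier to get $u_n$ and $v_n'$. Let $E$ be the orthogonal complement of $\{e\in\mathbb R^2:e\cdot\nabla u=0\}$. The momentum $\int\langle v'_n,e\cdot\nabla u_n\rangle$ tends to $0$, and it vanishes for $e\perp E$. The quadratic forms $\int|e\cdot\nabla u_n|^2$ converge to a form that is positive definite on $E$. So there are $e_n\to0$ such that $v_n=v_n'-e_n\cdot\nabla u_n$ has zero momentum. The envelope bound is immediate from these formulas.

The corresponding $H_n$ converge to $H$ in $W^{1,6/5}$. The linearization of the second constraint is $-2\Delta+t^2e^{2\gamma}+2fe^{-2\gamma}$, which is an isomorphism $W^{2,6/5}\to L^{6/5}$. The implicit function theorem gives solutions $\gamma_n\to\gamma$, and these are smooth by elliptic regularity. $\square$

## References

1. L. Andersson, N. Gudapati, J. Szeftel, *Global regularity for the 2+1 dimensional equivariant Einstein-wave map system*, Ann. PDE 3 (2017).
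2. H. Bahouri, J.-Y. Chemin, *Équations d'ondes quasilinéaires et estimations de Strichartz*, Amer. J. Math. 121 (1999).
3. H. Bahouri, J.-Y. Chemin, *Microlocal analysis, bilinear estimates and cubic quasilinear wave equation*, Astérisque 284 (2003).
4. Y. Choquet-Bruhat, *General Relativity and the Einstein Equations*, Oxford University Press, 2009.
5. Y. Choquet-Bruhat, V. Moncrief, *Existence theorem for solutions of Einstein's equations with 1 parameter spacelike isometry groups*, Proc. Sympos. Pure Math. 59 (1996).
6. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Global existence and scattering for rough solutions of a nonlinear Schrödinger equation on $\mathbb R^3$*, Comm. Pure Appl. Math. 57 (2004).
7. C. Gavrus, C. Jao, D. Tataru, *Wave maps on (1+2)-dimensional curved spacetimes*, arXiv:1810.05632.
8. C. Huneau, J. Luk, *Einstein equations under polarized U(1) symmetry in an elliptic gauge*, Comm. Math. Phys. 361 (2018).
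9. C. Huneau, J. Luk, *Trilinear compensated compactness and Burnett's conjecture in general relativity*, Ann. Sci. Éc. Norm. Supér. 57 (2024).
10. M. Ifrim, D. Tataru, *Global solutions for 1D cubic defocusing dispersive equations: Part I*, Forum Math. Pi 11 (2023).
11. S. Klainerman, M. Machedon, *Space-time estimates for null forms and the local existence theorem*, Comm. Pure Appl. Math. 46 (1993).
12. S. Klainerman, I. Rodnianski, *On the breakdown criterion in general relativity*, J. Amer. Math. Soc. 23 (2010).
13. S. Klainerman, I. Rodnianski, J. Szeftel, *The bounded $L^2$ curvature conjecture*, Invent. Math. 202 (2015).
14. S. Klainerman, I. Rodnianski, T. Tao, *A physical space approach to wave equation bilinear estimates*, J. Anal. Math. 87 (2002).
15. S. Klainerman, S. Selberg, *Remark on the optimal regularity for equations of wave maps type*, Comm. Partial Differential Equations 22 (1997).
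16. H. Koch, H. Smith, D. Tataru, *Sharp $L^p$ bounds on spectral clusters for Lipschitz metrics*, Amer. J. Math. 136 (2014).
17. J. Luk, M. Van de Moortel, *Nonlinear interaction of three impulsive gravitational waves I: main result and the geometric estimates*, arXiv:2101.08353.
18. V. Moncrief, *Reduction of Einstein's equations for vacuum space-times with spacelike U(1) isometry groups*, Ann. Physics 167 (1986).
19. F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
20. J. Shatah, M. Struwe, *The Cauchy problem for wave maps*, Int. Math. Res. Not. (2002).
21. H. Smith, D. Tataru, *Sharp local well-posedness results for the nonlinear wave equation*, Ann. of Math. 162 (2005).
22. T. Tao, *Global regularity of wave maps II. Small energy in two dimensions*, Comm. Math. Phys. 224 (2001).
23. D. Tataru, *On global existence and scattering for the wave maps equation*, Amer. J. Math. 123 (2001).
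24. D. Tataru, *Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III*, J. Amer. Math. Soc. 15 (2002).
25. A. Touati, *Einstein vacuum equations with U(1) symmetry in an elliptic gauge: local well-posedness and blow-up criterium*, arXiv:2101.09093.
26. Q. Wang, *Improved breakdown criterion for Einstein vacuum equations in CMC gauge*, Comm. Pure Appl. Math. 65 (2012).
27. S. Wang, Y. Zhou, *Physical space approach to wave equation bilinear estimates revisit*, Ann. PDE 10 (2024).
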